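\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newenvironment{Proof}{\par\medskip\noindent{\em Proof.} \rm}{\hfill$\square$\par\medbreak}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{corollary}[prop]{Corollary}
\newtheorem{theorem}[prop]{Theorem}

\newcommand{\real}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\Cov}{\mathop{\rm Cov}\nolimits}

\title{Hoeffding and Bennett inequalities for suprema of empirical processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $Z$ be the supremum of a family of sums of independent centered random variables bounded by one, and let $\sigma^2$ be the largest variance of these sums. We prove that both tails of $Z-E[Z]$ satisfy Bennett's inequality with variance $\sigma^2+2E[Z]$, without assuming that the summands are identically distributed. This optimal form of Talagrand's inequality was known for the right tail and identically distributed summands. On the right we obtain the sharper bound of Hoeffding, which also improves the known inequality in that case. The proofs use the covariance representation given by the Ornstein-Uhlenbeck semi-group. Two-sided estimates follow for Poisson integrals and for norms of infinitely divisible vectors.
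\end{abstract}

\noindent {\bf Key words:} Concentration, empirical processes, Talagrand's inequality, Bennett's inequality, covariance representation, Ornstein-Uhlenbeck semi-group, infinite divisibility.
\\
{\em Mathematics Subject Classification:} 60E15, 60F10, 60E07.

\section{Introduction and notation}

Let $T$ be a countable set and let $X_i=(X_{i,t})_{t\in T}$, $i=1,\ldots,n$, be independent random elements of $\real^T$, with respective laws $\mu_1,\ldots,\mu_n$, such that
\begin{equation}
\label{hyp}
E[X_{i,t}]=0 \quad\mbox{and}\quad X_{i,t}\leq 1, \qquad 1\leq i\leq n,\quad t\in T.
\end{equation}
Set
$$
Z=\sup_{t\in T}\sum_{i=1}^n X_{i,t},\qquad
\sigma^2=\sup_{t\in T}\sum_{i=1}^n E[X_{i,t}^2],\qquad
v=\sigma^2+2E[Z].
$$
We have $0\leq E[Z]\leq n$, and we assume that $0<\sigma^2<\infty$. Statements on the left tail of $Z$ are made under the further condition
\begin{equation}
\label{hyp2}
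X_{i,t}\geq -1, \qquad 1\leq i\leq n,\quad t\in T.
\end{equation}
Let also
$$
\phi(\lambda)=e^\lambda-\lambda-1,\qquad \kappa(\lambda)=\phi'(\lambda)=e^\lambda-1,\qquad h(y)=(1+y)\log(1+y)-y .
$$
When $T$ has one element, $v=\sigma^2$ and Bennett's inequality \cite{bennett} reads
\begin{equation}
\label{bennett}
\log E\big[e^{\lambda(Z-E[Z])}\big]\leq v\,\phi(\lambda),\qquad \lambda\geq 0 .
\end{equation}
Under \eqref{hyp2} the same bound holds for $E[Z]-Z$.

Talagrand \cite{talagrand} proved that for arbitrary $T$ the supremum $Z$ satisfies an inequality of this type, up to unspecified constants. The problem of the optimal constants was then studied by the entropy method in \cite{ledoux}, \cite{massart}, \cite{rio}, and Bousquet \cite{bousquet} obtained \eqref{bennett} itself when $\mu_1=\cdots=\mu_n$. Two cases were left open: summands that are not identically distributed, and the left tail. For the former, Klein and Rio \cite{kr} proved, under \eqref{hyp} and \eqref{hyp2},
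\begin{equation}
\label{kr1}
\log E\big[e^{\lambda(Z-E[Z])}\big]\leq \frac{v\lambda}{2}\left(\exp\Big(\frac{e^{2\lambda}-1}{2}\Big)-1\right),\qquad\lambda\geq 0.
\end{equation}
For the latter, improving on \cite{klein}, they proved
\begin{equation}
\label{kr2}
\log E\big[e^{-\lambda(Z-E[Z])}\big]\leq \frac{v}{9}\,\phi(3\lambda),\qquad\lambda\geq 0.
\end{equation}
To our knowledge these have remained the best bounds in terms of $v$, with \eqref{kr2} the best even for identically distributed summands. Accounts are given in \cite[Chapter~12]{blm} and \cite[Section~3.3]{gn}. Inequalities with other variance parameters are in \cite{samson}, and refinements of a different form, for the right tail in the identically distributed case, are in \cite{rio2}, \cite{marchina}.

Here we settle both cases. For arbitrary $\mu_1,\ldots,\mu_n$, we show that
\begin{equation}
\label{main1}
\log E\big[e^{\lambda(Z-E[Z])}\big]\leq n\log\left(\frac{ve^{\lambda}+ne^{-\lambda v/n}}{n+v}\right)\leq v\,\phi(\lambda),\qquad\lambda\geq 0,
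\end{equation}
and that under \eqref{hyp2},
\begin{equation}
\label{main2}
\log E\big[e^{-\lambda(Z-E[Z])}\big]\leq v\,\phi(\lambda),\qquad\lambda\geq 0 .
\end{equation}
The middle term of \eqref{main1} is the bound of Hoeffding \cite{hoeffding} for a single sum of variance $v$.

Our starting point is the covariance method (\cite{bgh}, \cite{houdre}), in the form given to it on Poisson space by Breton, Houdr\'e and Privault \cite{bhp}. These authors write $\Cov(F,e^{\lambda F})$ as an integral along the Ornstein-Uhlenbeck semi-group, use the kernel of the semi-group to express the integrand through increments of $F$ at two configurations, and deduce a differential inequality for the Laplace transform. They bound the integrand uniformly in the two configurations. For a supremum, such a bound does not produce the weak variance $\sigma^2$. We bound it instead in terms of $Z$ and of the generator applied to $Z$. Both terms then cancel if the semi-group also acts inside the exponential and $\lambda$ varies with time. Letting an exponent vary along a semi-group goes back to Gross \cite{gross}; for semi-group proofs of concentration see also \cite{ledouxbook}, \cite{joulin}.

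The paper is divided as follows. Section~\ref{sec:OU} reduces bounds on the Laplace transform of $Z$ to inequalities for a single random variable. These are proved for the right tail in Section~\ref{sec:right} and for the left tail in Section~\ref{sec:left}, where the optimality of the constants is also discussed. In Section~\ref{sec:poisson} we pass to suprema of Poisson integrals and to infinitely divisible vectors, with or without finite variance.

We end this section with some notation. We work on $\Omega=\Omega_0^n$ with the measure $\mu_1\otimes\cdots\otimes\mu_n$, where $\Omega_0=(-\infty,1]^T$, or $\Omega_0=[-1,1]^T$ under \eqref{hyp2}. For $x\in\Omega$ and $y\in\Omega_0$, let $x^{i,y}$ be obtained from $x$ by replacing $x_i$ with $y$, and let
$$
E_iF(x)=\int_{\Omega_0}F(x^{i,y})\,\mu_i(dy),\qquad D_iF=F-E_iF .
$$
The Ornstein-Uhlenbeck semi-group of the product space has generator $-\sum_iD_i$. At time $\log(1/u)$, $u\in[0,1]$, it is the operator
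$$
Q_u=\prod_{j=1}^n\big(uI+(1-u)E_j\big),
$$
and we write $Q_u^i$ for the same product without the factor $j=i$. It has the integral representation
\begin{equation}
\label{kernel}
Q_uF(x)=\int_\Omega F(z)\,q_u(x,dz),\qquad q_u(x,\cdot)=\bigotimes_{j=1}^n\big(u\,\epsilon_{x_j}+(1-u)\mu_j\big),
\end{equation}
where $\epsilon_y$ is the Dirac measure at $y$. The $E_i$ are commuting projections, so that
\begin{equation}
\label{comm}
D_iQ_u=Q_uD_i=u\,Q_u^iD_i,\qquad \frac{d}{du}Q_u=\sum_{i=1}^nQ_u^iD_i .
\end{equation}

\section{Laplace transform bounds along the semi-group}
\label{sec:OU}

The following identity is the product space form of Lemma~2.1 of \cite{bhp}.

\begin{lemma}
\label{lem:cov}
For $F,G\in L^2(\Omega)$ we have
\begin{equation}
\label{cov}
E\Big[G\,\frac{d}{du}Q_uF\Big]=\sum_{i=1}^nE\big[E_i[G\,Q_u^iD_iF]\big],\qquad 0\leq u\leq 1,
\end{equation}
and the integral of \eqref{cov} over $[0,1]$ is $\Cov(F,G)$.
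\end{lemma}
\begin{Proof}
Use the second relation in \eqref{comm}, together with $Q_1F=F$ and $Q_0F=E[F]$.
\end{Proof}

We apply \eqref{cov} with $F=Z$, and first describe the functions $Q_u^iD_iZ$. Let $\cA_+$ be the class of triples $(Y,V,\delta)$, where $\delta\geq 0$ is a number and $Y,V$ are square-integrable random variables on a common probability space, such that
\begin{equation}
\label{class}
E[Y]=E[V]=0,\qquad V\leq 1,\qquad V-\delta\leq Y\leq 1 .
\end{equation}
Let $\cA_-$ be the subclass for which, in addition, $V\geq -1$ and $Y$ takes its values in an interval of length $2$. We write $Z_u=Q_uZ$ and $Z_u'=\frac{d}{du}Z_u$.

\begin{lemma}
\label{lem:structure}
Let $T$ be finite, let $u\in[0,1]$, and let $Y_i=Q_u^iD_iZ$. There are non-negative measurable functions $s_i,\delta_i$ on $\Omega$, $i=1,\ldots,n$, such that
\begin{equation}
\label{sums}
\sum_{i=1}^ns_i\leq\sigma^2,\qquad \sum_{i=1}^n\delta_i=Z_u-uZ_u',
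\end{equation}
and with the following property. For every $x\in\Omega$ and every $i$, there is a random variable $V$ on $(\Omega_0,\mu_i)$ such that $E[V^2]\leq s_i(x)$ and
$$
\big(y\mapsto Y_i(x^{i,y}),\ V,\ \delta_i(x)\big)\in\cA_+ .
$$
Under \eqref{hyp2} this triple belongs to $\cA_-$.
\end{lemma}
\begin{Proof}
For $z\in\Omega$ and $t\in T$ let
$$
a_{i,t}(z)=\sum_{j\neq i}z_{j,t},\qquad d_{i,t}(z)=E_iZ(z)-a_{i,t}(z),\qquad s_{i,t}=E[X_{i,t}^2].
$$
We have $Z(z^{i,y})=\max_t\,(a_{i,t}(z)+y_t)$. Integrating in $y$ gives $E_iZ(z)\geq\max_ta_{i,t}(z)$, so $d_{i,t}\geq 0$. Moreover $Z(z^{i,y})\leq\max_ta_{i,t}(z)+1$. Hence, for every $t\in T$ and $y\in\Omega_0$,
\begin{equation}
\label{sandwich}
y_t-d_{i,t}(z)\leq D_iZ(z^{i,y})\leq 1 .
\end{equation}
Under \eqref{hyp2} we also have $Z(z^{i,y})\geq\max_ta_{i,t}(z)-1$, so the oscillation of $y\mapsto D_iZ(z^{i,y})$ is at most $2$.

Let $\tau(z)$ be the first $t$, in some fixed order, at which the maximum defining $Z(z)$ is attained. Then $a_{i,\tau(z)}(z)=Z(z)-z_{i,\tau(z)}$, that is, $d_{i,\tau(z)}(z)=z_{i,\tau(z)}-D_iZ(z)$. Summing over $i$,
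\begin{equation}
\label{euler}
\sum_{i=1}^nd_{i,\tau(z)}(z)=Z(z)-\sum_{i=1}^nD_iZ(z),\qquad \sum_{i=1}^ns_{i,\tau(z)}\leq\sigma^2 .
\end{equation}
Now define
$$
s_i(x)=\int_\Omega s_{i,\tau(z)}\,q_u(x,dz),\qquad
\delta_i(x)=\int_\Omega d_{i,\tau(z)}(z)\,q_u(x,dz),
$$
and, for given $x$,
$$
V(y)=\int_\Omega y_{\tau(z)}\,q_u(x,dz).
$$
By \eqref{comm} we have $Q_u\sum_iD_iZ=uZ_u'$, so \eqref{sums} follows from \eqref{euler}. The variable $V$ is a convex combination of the coordinates $y_t$. It is therefore centered, it has the same bounds as these coordinates, and $E[V^2]\leq s_i(x)$ by Jensen's inequality. Finally, by \eqref{kernel},
$$
Y_i(x^{i,y})=\int_\Omega D_iZ(z^{i,y})\,q_u(x,dz).
$$
This function of $y$ is centered under $\mu_i$, and it is square-integrable since $T$ is finite. Under \eqref{hyp2} its oscillation is at most $2$. Taking $t=\tau(z)$ in \eqref{sandwich} and integrating in $z$ gives $V(y)-\delta_i(x)\leq Y_i(x^{i,y})\leq 1$.
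\end{Proof}

Note that the same maximizer $\tau$ is used for all $i$. The proof in \cite{bousquet} uses, for each $i$, a maximizer of the sum from which $X_i$ has been removed, and this is where the equality of the laws $\mu_i$ is needed.

For a sign $\eps\in\{+,-\}$, identified with $\pm1$, let
$$
J_\eps(\theta,Y)=\frac{d}{d\theta}\log E[e^{\eps\theta Y}]=\eps\,\frac{E[Ye^{\eps\theta Y}]}{E[e^{\eps\theta Y}]},\qquad\theta\geq 0.
$$
The next proposition is the basis of all our estimates.

\begin{prop}
\label{prop:main}
Let $\lambda_0>0$ and $\eps\in\{+,-\}$. Let $\alpha,\beta,\gamma$ be continuous functions on $[0,\lambda_0]$, with $\beta,\gamma\geq 0$, such that
\begin{equation}
\label{local}
J_\eps(\theta,Y)\leq\alpha(\theta)+\gamma(\theta)E[V^2]+\beta(\theta)\,\delta,\qquad 0\leq\theta\leq\lambda_0,
\end{equation}
for all $(Y,V,\delta)\in\cA_\eps$. If $\eps=-$, assume moreover that \eqref{hyp2} holds, that $\beta\leq 1$, and that $\beta(0)<1$. Then
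\begin{equation}
\label{global}
\log E\big[e^{\eps\lambda_0(Z-E[Z])}\big]\leq\int_0^{\lambda_0}\big(n\alpha(\theta)+\gamma(\theta)\sigma^2+\beta(\theta)E[Z]\big)\,d\theta .
\end{equation}
\end{prop}
\begin{Proof}
Let finite sets increase to $T$. The corresponding suprema increase to $Z$, their means increase to $E[Z]$, and their variance parameters are at most $\sigma^2$. By Fatou's lemma we may therefore assume that $T$ is finite. Let
$$
L(u,\lambda)=\log E\big[e^{\eps\lambda(Z_u-E[Z])}\big],\qquad
\widehat E[G]=\frac{E[Ge^{\eps\lambda Z_u}]}{E[e^{\eps\lambda Z_u}]},
$$
for $0\leq u\leq 1$ and $\lambda>0$. The variable $Z_u$ is a polynomial in $u$ with square-integrable coefficients, and $\eps Z_u\leq n$. By dominated convergence $L$ is of class ${\cal C}^1$, with
\begin{equation}
\label{partial}
\partial_uL=\eps\lambda\,\widehat E[Z_u'],\qquad \partial_\lambda L=\eps\big(\widehat E[Z_u]-E[Z]\big).
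\end{equation}

Fix $u,\lambda$ with $\theta:=\lambda u\leq\lambda_0$, and let $Y_i,s_i,\delta_i$ be as in Lemma~\ref{lem:structure}. By \eqref{comm} we have $Z_u=E_iZ_u+uY_i$. Hence
$$
\eps\,E_i\big[Y_ie^{\eps\lambda Z_u}\big]=J_i\,E_i\big[e^{\eps\lambda Z_u}\big],\qquad\mbox{where}\quad J_i=\eps\,\frac{E_i[Y_ie^{\eps\theta Y_i}]}{E_i[e^{\eps\theta Y_i}]}
$$
does not depend on $x_i$. Relation \eqref{cov}, with $F=Z$ and $G=e^{\eps\lambda Z_u}$, then gives
$$
\eps\,\widehat E[Z_u']=\widehat E\Big[\sum_{i=1}^nJ_i\Big].
$$
By Lemma~\ref{lem:structure} and \eqref{local} we have $J_i\leq\alpha+\gamma s_i+\beta\delta_i$ at every point of $\Omega$, where $\alpha,\beta,\gamma$ are evaluated at $\theta$. Using \eqref{sums} we obtain
\begin{equation}
\label{diffineq}
\eps\,\widehat E[Z_u']\leq n\alpha+\gamma\sigma^2+\beta\,\widehat E[Z_u-uZ_u'] .
\end{equation}

We integrate \eqref{diffineq} along the curve
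$$
\lambda(\theta)=\lambda_0+\eps\int_\theta^{\lambda_0}\beta(r)\,dr,\qquad u(\theta)=\frac{\theta}{\lambda(\theta)},\qquad 0\leq\theta\leq\lambda_0 .
$$
The assumptions on $\beta$ ensure that $\lambda(\theta)\geq\theta$ and $\lambda(0)>0$. Thus $u(\theta)\in[0,1]$, with $u(0)=0$ and $u(\lambda_0)=1$, and
$$
\lambda'=-\eps\beta,\qquad u'=\frac{1+\eps u\beta}{\lambda}.
$$
Let $H(\theta)=L(u(\theta),\lambda(\theta))$. From \eqref{partial} and \eqref{diffineq},
\begin{eqnarray*}
H'(\theta)&=&(\eps+u\beta)\,\widehat E[Z_u']-\beta\big(\widehat E[Z_u]-E[Z]\big)\\
&=&\eps\,\widehat E[Z_u']-\beta\,\widehat E[Z_u-uZ_u']+\beta E[Z]\\
&\leq&n\alpha+\gamma\sigma^2+\beta E[Z].
\end{eqnarray*}
Since $Z_0=E[Z]$ we have $H(0)=0$, while $H(\lambda_0)$ is the left-hand side of \eqref{global}.
\end{Proof}

\section{The right tail}
\label{sec:right}

Two lemmas are needed to check \eqref{local} on $\cA_+$. The first one is close to a step in the proof of \cite{bousquet}.

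\begin{lemma}
\label{lem:var}
For $(Y,V,\delta)\in\cA_+$ we have $E[Y^2]\leq E[V^2]+2\delta$.
\end{lemma}
\begin{Proof}
The variable $R=Y-V+\delta$ is non-negative and has mean $\delta$. Since $Y$ is centered and $Y\leq 1$,
$$
E[Y^2]-E[V^2]\leq 2E[(Y-V)Y]=2E[RY]\leq 2\delta .
$$
\end{Proof}

For $w\geq 0$ and $\theta\geq 0$ let
$$
\ell(\theta,w)=\log\frac{we^\theta+e^{-\theta w}}{1+w},\qquad
j(\theta,w)=\partial_\theta\ell(\theta,w)=1-\frac{1+w}{1+we^{\theta(1+w)}} .
$$
Thus $\ell(\cdot,w)$ is the log-Laplace transform of the centered law on $\{-w,1\}$, whose variance is $w$. It is classical that this law maximizes the Laplace transform among centered laws on $(-\infty,1]$ with variance $w$, and that $\ell$ is concave in $w$, cf.~\cite{bennett}, \cite{hoeffding}. We need the same two facts for the derivative $j$.

\begin{lemma}
\label{lem:j}
Let $\theta\geq 0$.
\begin{description}
\item{(i)} If $Y\leq 1$ is centered with variance $w$, then $J_+(\theta,Y)\leq j(\theta,w)$.
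\item{(ii)} The function $j(\theta,\cdot)$ is non-decreasing and concave on $\real_+$, and $j(\theta,w)\leq\kappa(\theta)w$.
\end{description}
\end{lemma}
\begin{Proof}
$(i)$ Let $U=1-Y$ and $c=1+w$. Then $U\geq 0$, $E[U]=1$ and $E[U^2]=c$. Jensen's inequality under the probability measure with density $U$ gives $E[Ue^{-rU}]\geq e^{-rc}$, $r\geq 0$. Consequently
$$
E[e^{-\theta U}]=1-\int_0^\theta E[Ue^{-rU}]\,dr\leq\frac{w+e^{-\theta c}}{c},
$$
and
$$
J_+(\theta,Y)=1-\frac{E[Ue^{-\theta U}]}{E[e^{-\theta U}]}\leq 1-\frac{ce^{-\theta c}}{w+e^{-\theta c}}=j(\theta,w).
$$

\noindent $(ii)$ Let $a_k=\int_0^\theta r^ke^{r(1+w)}dr$ and $A=wa_0$, so that $j=A/(1+A)$. With primes denoting derivatives in $w$, we have $A'=a_0+wa_1\geq 0$ and $A''=2a_1+wa_2$. Hence $j$ is non-decreasing, and
\begin{eqnarray*}
-(1+A)^3j''&=&2A'^2-(1+A)A''\\
&=&2(a_0^2-a_1)+w(2a_0a_1-a_2)+w^2(2a_1^2-a_0a_2).
\end{eqnarray*}
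Clearly $a_0\geq\theta$, $a_1\leq\theta a_0$ and $a_2\leq\theta a_1$. Also $2a_1\geq\theta a_0$, because $r\mapsto e^{r(1+w)}$ is increasing. Therefore
$$
a_0^2\geq\theta a_0\geq a_1,\qquad 2a_0a_1\geq\theta a_1\geq a_2,\qquad 2a_1^2\geq\theta a_0a_1\geq a_0a_2,
$$
and $j$ is concave. At $w=0$ we have $j=0$ and $j'=a_0=\kappa(\theta)$, which gives the last assertion.
\end{Proof}

We can now prove \eqref{main1}.

\begin{theorem}
\label{th:right}
Under \eqref{hyp} we have
\begin{equation}
\label{right}
\log E\big[e^{\lambda(Z-E[Z])}\big]\leq n\,\ell\Big(\lambda,\frac vn\Big)\leq v\,\phi(\lambda),\qquad\lambda\geq 0 .
\end{equation}
Consequently, for $0<x<n$,
\begin{equation}
\label{hoefftail}
P(Z-E[Z]\geq x)\leq\left[\Big(\frac{v}{v+x}\Big)^{v+x}\Big(\frac{n}{n-x}\Big)^{n-x}\right]^{\frac{n}{n+v}} .
\end{equation}
\end{theorem}
\begin{Proof}
Let $w=v/n$, and take
$$
\gamma(\theta)=\partial_wj(\theta,w),\qquad\beta(\theta)=2\gamma(\theta),\qquad\alpha(\theta)=j(\theta,w)-w\gamma(\theta).
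$$
Let $(Y,V,\delta)\in\cA_+$. Lemmas~\ref{lem:var} and \ref{lem:j} show that $\gamma\geq 0$ and, by bounding the concave function $j(\theta,\cdot)$ by its tangent at $w$, that
$$
J_+(\theta,Y)\leq j\big(\theta,E[V^2]+2\delta\big)\leq\alpha(\theta)+\gamma(\theta)E[V^2]+\beta(\theta)\delta .
$$
Proposition~\ref{prop:main} applies, and the integrand in \eqref{global} is $n\alpha+\gamma v=nj(\theta,w)$. This proves the first inequality in \eqref{right}. The second follows by integrating $nj(\theta,w)\leq v\kappa(\theta)$. Markov's inequality with
$$
\lambda=\frac{n}{n+v}\log\frac{1+x/v}{1-x/n}
$$
gives \eqref{hoefftail}.
\end{Proof}

When $T$ has one element, \eqref{hoefftail} is Theorem~3 of \cite{hoeffding}. When the $X_i$ are identically distributed, the weaker of the two bounds in \eqref{right} is the inequality of \cite{bousquet}.

\section{The left tail}
\label{sec:left}

The preceding argument cannot be applied to $-Y$, since for $(Y,V,\delta)\in\cA_-$ the variable $Y$ may take values below $-1$. In addition, Proposition~\ref{prop:main} now requires $\beta\leq 1$. We prove \eqref{local} first with $\beta=2\kappa$, then with $\beta=1$. In both cases we use the inequality
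\begin{equation}
\label{elem}
x(1-e^{-\theta x})\leq\kappa(\theta)x^2,\qquad x\geq -1,\quad\theta\geq 0,
\end{equation}
which holds because $(1-e^{-\theta x})/x$ is non-increasing in $x$.

\begin{lemma}
\label{lem:small}
For $(Y,V,\delta)\in\cA_-$ and $0\leq\theta\leq 1/2$ we have
$$
J_-(\theta,Y)\leq\kappa(\theta)\big(E[V^2]+2\delta\big).
$$
\end{lemma}
\begin{Proof}
Let $g(x)=x(1-e^{-\theta x})\geq 0$. Since $Y$ is centered we have $E[e^{-\theta Y}]\geq 1$, and
$$
J_-(\theta,Y)=\frac{E[g(Y)]}{E[e^{-\theta Y}]}\leq E[g(Y)].
$$
On $(-\infty,1]$ the function $g''(x)=\theta e^{-\theta x}(2-\theta x)$ is non-negative and non-increasing. Thus $g$ is convex there, and $g'$ is non-decreasing and concave. Let $y\in[0,1]$ be the essential supremum of $Y$, so that $Y\in[y-2,y]$ a.s. As before, $R=Y-V+\delta\geq 0$ has mean $\delta$. By convexity of $g$ and \eqref{elem},
\begin{eqnarray}
\nonumber
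E[g(Y)]&\leq&E[g(V)]+E[(R-\delta)g'(Y)]\\
\label{tangent}
&\leq&\kappa(\theta)E[V^2]+\delta\big(g'(y)-E[g'(Y)]\big).
\end{eqnarray}
The function $g'$ lies above its chord on $[y-2,y]$, and $Y$ is centered. Hence
$$
g'(y)-E[g'(Y)]\leq\frac y2\big(g'(y)-g'(y-2)\big)=\frac{1-w}{2}\int_{-1}^1g''(x-w)\,dx,
$$
where $w=1-y$. For $|x|\leq 1$ we have $2-\theta x\geq 1$, so that
$$
g''(x-w)\leq e^{\theta w}(1+\theta w)g''(x)\leq e^{w}g''(x).
$$
As $(1-w)e^w\leq 1$, we get
$$
g'(y)-E[g'(Y)]\leq\frac{g'(1)-g'(-1)}{2}=\sinh\theta+\theta\cosh\theta\leq 2\kappa(\theta).
$$
In the last step we used $\sinh\theta\leq\kappa(\theta)$ and $\cosh\theta\leq 1+\theta^2\leq 1+\theta/2$. It remains to insert this bound in \eqref{tangent}.
\end{Proof}

In the rest of this section $\theta_*=0.765$. Since $e^{\theta_*}=2.1489\ldots$, we have
\begin{equation}
\label{numbers}
2\phi(\theta_*)\geq\theta_*\qquad\mbox{and}\qquad(1+\theta_*)e^{-\theta_*}\geq 0.82 .
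\end{equation}

\begin{lemma}
\label{lem:medium}
For $(Y,V,\delta)\in\cA_-$ and $0<\theta\leq\theta_*$ we have
$$
J_-(\theta,Y)\leq\kappa(\theta)E[V^2]+\delta .
$$
\end{lemma}
\begin{Proof}
Write $J=J_-(\theta,Y)$, $\kappa=\kappa(\theta)$ and $r=J-\delta$. We must show that $r\leq\kappa E[V^2]$, and we may assume that $r>0$. The derivative of $J_-(\cdot,Y)$ is the variance of a law carried by an interval of length $2$, so it is at most $1$. As $J_-(0,Y)=0$, this gives $r\leq J\leq\theta$. Let $U=Y+J$ and $k(z)=ze^{-\theta z}$. By \eqref{class} and the definition of $J$,
$$
V+r\leq U\leq 1+\theta,\qquad E[k(U)]=0 .
$$
Let $q(x)=r+(1-\theta r)x-\kappa x^2$. We claim that
\begin{equation}
\label{claim}
e^{\theta r}k(U)\geq q(V).
\end{equation}
Taking expectations in \eqref{claim} gives $0\geq r-\kappa E[V^2]$, which proves the lemma.

From \eqref{elem} and $e^{-\theta V}\geq 1-\theta V$ we get
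$$
e^{\theta r}k(V+r)=(V+r)e^{-\theta V}\geq q(V).
$$
The function $k$ increases on $(-\infty,1/\theta]$ and decreases on $[1/\theta,\infty)$. If $\theta\leq 3/5$, then $1+\theta\leq 1/\theta$, so $k(U)\geq k(V+r)$ and \eqref{claim} holds. If $3/5\leq\theta\leq\theta_*$, then $k(U)\geq\min(k(V+r),k(1+\theta))$, and it suffices to check that
$$
e^{\theta r}k(1+\theta)\geq\max_{x\in\real}q(x)=r+\frac{(1-\theta r)^2}{4\kappa}.
$$
In this range we have $1/(4\kappa)\leq 1/(4\kappa(3/5))\leq 0.305$. Moreover $(1+\theta)e^{-\theta}$ is decreasing, so by \eqref{numbers},
$$
e^{\theta r}k(1+\theta)=(1+\theta)e^{-\theta}e^{-\theta(\theta-r)}\geq 0.82\big(1-\theta(\theta-r)\big).
$$
We are left with the inequality
$$
0.82\big(1-\theta(\theta-r)\big)\geq r+0.305(1-\theta r)^2,\qquad 0\leq r\leq\theta .
$$
Its left-hand side is affine in $r$ and its right-hand side is convex, so only the endpoints need to be considered. At $r=0$ it follows from $0.82(1-\theta_*^2)\geq 0.34$. At $r=\theta$ it reads
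$$
0.82\geq\theta+0.305(1-\theta^2)^2.
$$
Here the right-hand side is increasing on $[0,1]$, since its derivative is $1-1.22\,\theta(1-\theta^2)>0$, and its value at $\theta_*$ is less than $0.818$.
\end{Proof}

The two lemmas yield \eqref{main2}.

\begin{theorem}
\label{th:left}
Under \eqref{hyp} and \eqref{hyp2} we have
\begin{equation}
\label{left}
\log E\big[e^{-\lambda(Z-E[Z])}\big]\leq v\,\phi(\lambda),\qquad\lambda\geq 0 .
\end{equation}
\end{theorem}
\begin{Proof}
First let $0<\lambda\leq\theta_*$. Take $\alpha=0$, $\gamma=\kappa$ and $\beta=\min(2\kappa,1)$. Condition \eqref{local} holds on $\cA_-$, by Lemma~\ref{lem:small} for $\theta\leq\log(3/2)$, where $\beta=2\kappa$, and by Lemma~\ref{lem:medium} for $\log(3/2)\leq\theta\leq\theta_*$, where $\beta=1$. Since $\beta\leq 1$ and $\beta(0)=0$, Proposition~\ref{prop:main} gives
$$
\log E\big[e^{-\lambda(Z-E[Z])}\big]\leq\sigma^2\phi(\lambda)+E[Z]\int_0^\lambda\min(2\kappa(\theta),1)\,d\theta\leq v\,\phi(\lambda).
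$$
Next let $\lambda\geq\theta_*$, and fix any $t\in T$. From $Z\geq\sum_iX_{i,t}$ and Bennett's inequality for the single sum $-\sum_iX_{i,t}$, we get
$$
\log E\big[e^{-\lambda(Z-E[Z])}\big]\leq\sigma^2\phi(\lambda)+\lambda E[Z].
$$
Since $\phi(\lambda)/\lambda$ is increasing, \eqref{numbers} shows that $\lambda\leq 2\phi(\lambda)$, and \eqref{left} follows.
\end{Proof}

The two tails of $Z$ thus obey the same estimates as those of a single sum.

\begin{corollary}
\label{cor:tails}
Under \eqref{hyp} we have, for all $x,y>0$,
$$
P(Z-E[Z]\geq x)\leq\exp\Big(-v\,h\Big(\frac xv\Big)\Big)\leq\exp\Big(-\frac{x^2}{2v+2x/3}\Big)
$$
and
$$
P\Big(Z-E[Z]\geq\sqrt{2vy}+\frac y3\Big)\leq e^{-y}.
$$
If \eqref{hyp2} also holds, the same inequalities are true for $E[Z]-Z$.
\end{corollary}
\begin{Proof}
Apply Markov's inequality to \eqref{right} or \eqref{left}. The first bound corresponds to $\lambda=\log(1+x/v)$. The other two follow in the usual way from $\phi(\lambda)\leq\lambda^2/(2-2\lambda/3)$, $0\leq\lambda<3$, cf.~\cite[Sections~2.4 and 2.7]{blm}.
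\end{Proof}

In \cite{kr}, the denominator $2v+2x/3$ is $2v+3x$ on the right and $2v+2x$ on the left. For large $x$ and fixed $v$, the exponent $vh(x/v)$ is equivalent to $x\log x$, whereas the exponents obtained there from \eqref{kr1} and \eqref{kr2} are equivalent to $\frac x4\log\log x$ and $\frac x3\log x$ respectively.

\subsection*{Optimality}

The first inequality in \eqref{right} is an equality when $T$ has one element and the summands have a common centered law on $\{-w,1\}$. Letting $n\to\infty$ with $nw$ fixed, and changing signs for the left tail, shows that $\phi$ cannot be replaced by a smaller function in \eqref{right} or in \eqref{left}. The coefficient of $E[Z]$ in $v$ cannot be lowered either.

\begin{prop}
\label{prop:sharp}
Let $\eps\in\{+,-\}$ and $c\geq 0$. Assume that
$$
\log E\big[e^{\eps\lambda(Z-E[Z])}\big]\leq(\sigma^2+cE[Z])\,\phi(\lambda),\qquad\lambda\geq 0,
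$$
whenever \eqref{hyp} and \eqref{hyp2} hold. Then $c\geq 2$.
\end{prop}
\begin{Proof}
Fix $\rho\in(0,1)$. Let $T$ be the set of $t\in\{\rho,1\}^n$ having at most $\sqrt n$ coordinates equal to $1$. Let $X_{i,t}=t_i(\eta_i-1/n)$, where the $\eta_i$ are independent Bernoulli variables with mean $1/n$, and let $N_n=\sum_i\eta_i$. Then $|Z|\leq N_n+1$, and
$$
Z=\Big(1-\frac1n\Big)N_n-\rho\Big(1-\frac{N_n}{n}\Big)\qquad\mbox{on }\{N_n\leq\sqrt n\}.
$$
As $n\to\infty$ we have $\sigma^2\to\rho^2$ and $E[Z]\to 1-\rho$, and $Z-E[Z]$ converges in law to a centered Poisson variable with parameter $1$. By Fatou's lemma,
$$
\phi(\eps\lambda)\leq\big(\rho^2+c(1-\rho)\big)\phi(\lambda),\qquad\lambda\geq 0.
$$
Letting $\lambda\to 0$ gives $c\geq 1+\rho$, and we then let $\rho\to 1$.
\end{Proof}

Note also that the bound $n\ell(\lambda,v/n)$ is false for the left tail. Take $n=1$, and two variables with values $(-1,1,0)$ and $(-1,0,1)$ on a uniform three-point space. Then $E[Z]-Z=4/3$ with probability $1/3$, whereas $\ell(\lambda,v)\leq\lambda$ for all $\lambda\geq 0$.

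\section{Application to Poisson functionals}
\label{sec:poisson}

Let $\omega$ be a Poisson random measure on a measurable space $S$, with $\sigma$-finite intensity $\nu$. For $f\in L^2(S,\nu)$ let $I_1(f)=\int_Sf\,(d\omega-d\nu)$.

\begin{corollary}
\label{cor:poisson}
Let ${\cal F}$ be a countable subset of $L^2(S,\nu)$ such that $|f|\leq R$ for all $f\in{\cal F}$. Let
$$
Z=\sup_{f\in{\cal F}}I_1(f),\qquad\sigma^2=\sup_{f\in{\cal F}}\int_Sf^2d\nu ,
$$
and assume that $\sigma^2$ and $E[Z]$ are finite. Then
\begin{equation}
\label{poisson}
\log E\big[e^{\lambda(Z-E[Z])}\big]\leq\frac{\sigma^2+2RE[Z]}{R^2}\,\phi(R|\lambda|),\qquad\lambda\in\real .
\end{equation}
\end{corollary}
\begin{Proof}
By homogeneity we may take $R=1$. As in the proof of Proposition~\ref{prop:main}, we may assume that ${\cal F}$ is finite. Suppose first that $0<a:=\nu(S)<\infty$. For $n\geq a$ let
$$
X_{i,f}=\eta_if(\xi_i)-\frac1n\int_Sf\,d\nu,\qquad 1\leq i\leq n,\quad f\in{\cal F},
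$$
where the $\eta_i$ are Bernoulli with mean $a/n$, the $\xi_i$ have law $\nu/a$, and all are independent. The $X_{i,f}$ are centered and bounded by $1+a/n$ in absolute value, and $\sum_iE[X_{i,f}^2]\leq\sigma^2$. The vector $(\sum_iX_{i,f})_{f\in{\cal F}}$ is bounded in $L^2$ and converges in law to $(I_1(f))_{f\in{\cal F}}$. The suprema therefore converge in law to $Z$, and their means converge to $E[Z]$. We apply Theorems~\ref{th:right} and \ref{th:left} to $X_{i,f}/(1+a/n)$, and conclude by Fatou's lemma.

In general, let $S_k$ be sets of finite measure increasing to $S$. Then $I_1(f{\bf 1}_{S_k})$ converges to $I_1(f)$ in $L^2$, and the same limiting argument applies.
\end{Proof}

For $\lambda\geq 0$, \eqref{poisson} can also be deduced from \cite{bousquet} by the same approximation, so the new case is $\lambda<0$. Two-sided bounds for these suprema, with larger constants, go back to \cite{rb}.

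\subsection*{Norms of infinitely divisible vectors}

Let $\Vert\cdot\Vert$ be any norm on $\real^d$, with dual norm $\Vert\cdot\Vert_*$. Let $F$ be an infinitely divisible vector in $\real^d$ with L\'evy measure $\nu$ and no Gaussian part. For each $R>0$ there is $b_R\in\real^d$ such that, in law,
$$
F=b_R+F_R+\int_{\{\Vert y\Vert>R\}}y\,\omega(dy),\qquad F_R=\int_{\{\Vert y\Vert\leq R\}}y\,(\omega(dy)-\nu(dy)).
$$
Set
$$
m_R=E[\Vert F_R\Vert],\qquad\sigma_R^2=\sup_{\Vert\xi\Vert_*\leq 1}\int_{\{\Vert y\Vert\leq R\}}\langle\xi,y\rangle^2\nu(dy),\qquad v_R=\sigma_R^2+2Rm_R .
$$
These quantities are finite without any moment assumption on $F$. Truncating the configuration as in \cite{hm} and \cite{bhp} gives the following estimate, whose constants depend neither on the dimension nor on the norm.

\begin{corollary}
\label{cor:id}
For $\eps\in\{+,-\}$, $x>0$, and every $R>0$ such that $v_R>0$, we have
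$$
P\big(\eps(\Vert F-b_R\Vert-m_R)\geq x\big)\leq\exp\left(-\frac{v_R}{R^2}\,h\Big(\frac{Rx}{v_R}\Big)\right)+1-e^{-\nu(\{\Vert y\Vert>R\})} .
$$
\end{corollary}
\begin{Proof}
With probability $e^{-\nu(\{\Vert y\Vert>R\})}$ the configuration $\omega$ has no point outside the ball of radius $R$, and then $F-b_R=F_R$. The variable $\Vert F_R\Vert$ is the supremum of $I_1(f_\xi)$, where $f_\xi(y)=\langle\xi,y\rangle{\bf 1}_{\{\Vert y\Vert\leq R\}}$ and $\xi$ ranges over a countable dense subset of the dual unit ball. We conclude by Corollary~\ref{cor:poisson} and Markov's inequality.
\end{Proof}

When $\nu$ is carried by the ball of radius $R$, the last term vanishes and $b_R=E[F]$. Using $\sqrt{2v_Ry}\leq\sigma_R\sqrt{2y}+\rho m_R+Ry/\rho$, we then obtain, for all $\rho,y>0$,
$$
P\left(\big|\,\Vert F-E[F]\Vert-m_R\big|\geq\rho m_R+\sigma_R\sqrt{2y}+\Big(\frac13+\frac1\rho\Big)Ry\right)\leq 2e^{-y}.
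$$
The dimension free estimates of \cite[Section~3]{bhp} concern the right tail, above twice the mean, of the Euclidean norm of a vector with independent components. For infinitely divisible vectors with bounded jumps, the last inequality covers both tails, every norm, and dependent components.

\end{document}
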